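\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\N{\mathbb{N}}
\newcommand\A{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\ZZ{\mathrm{Z}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{The structure of Host--Kra--Ziegler systems of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable abelian group. Jamneshan, Shalom and Tao proved that the ergodic $\Gamma$-systems of order $2$ are the inverse limits of translational systems of locally compact $2$-step nilpotent groups. We classify the ergodic $\Gamma$-systems of every order $k$. They are the double coset systems $K\backslash G/\Lambda$, where $G$ is a $k$-step nilpotent Polish group, $K$ is totally disconnected, and a torsion-free cover of $\Gamma$ acts by translations. We also show that the order $2$ theorem has no literal extension. Unless $\Gamma$ is the product of a finitely generated group and a group of bounded exponent, some ergodic $\Gamma$-system of order $3$ is not an inverse limit of nilpotent translational systems. Two further results show that neither the cover of $\Gamma$ nor the loss of local compactness can be avoided.
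\end{abstract}

\maketitle

\section{Introduction}

Furstenberg's proof \cite{furstenberg} of Szemer\'edi's theorem led to the question of which part of a measure-preserving system governs the averages
\[
\frac1N\sum_{n=1}^N \prod_{i=1}^{k+1} f_i\circ T^{in}.
\]
Conze and Lesigne \cite{cl} treated the case $k=2$. Host and Kra \cite{hk} and Ziegler \cite{ziegler} answered the question for all $k$: the averages are governed by a canonical factor, and this factor is an inverse limit of $k$-step nilsystems.

The same factors exist for actions of any countable abelian group, where they are the ergodic counterparts of the obstructions to Gowers uniformity on finite abelian groups. On the combinatorial side, an inverse theorem in terms of nilmanifolds is now known for all finite abelian groups and all orders \cite{cgs-embed}. On the ergodic side, the second factor was classified by Jamneshan, Shalom and Tao \cite{jst}. The problem for higher orders is recorded as open in \cite{jst-td} and in \cite{ajs}. In this paper we give a classification for all groups and all orders, and we show that its differences from the order $2$ theorem are forced.

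\subsection{A note on conventions}

Acting groups are countable and abelian, compact spaces are metrizable, and $\T=\R/\Z$. Measure-preserving systems are separable. Any system is an inverse limit of separable ones, so our classification also describes inseparable systems up to inverse limits.

\begin{definition}[Translational and double coset systems]\label{def-trans}\
\begin{itemize}
\item[(i)] A \emph{nilpotent translational $\Gamma$-system} is a compact quotient $G/\Lambda$ of a nilpotent Polish group by a closed subgroup, with a $G$-invariant probability measure, on which $\Gamma$ acts through a homomorphism $\phi\colon\Gamma\to G$.
\item[(ii)] It has \emph{degree $k$} if there are closed subgroups $G=G_1\geq G_2\geq\dots\geq G_{k+1}=\{1\}$ such that $[G_i,G_j]\leq G_{i+j}$ and every $G_i\Lambda/\Lambda$ is compact.
\item[(iii)] Let $K\leq G$ be a closed subgroup, normalized by $\phi(\Gamma)$, whose orbit relation on $G/\Lambda$ is closed. The compact space $K\backslash G/\Lambda$, with the induced measure and action, is a \emph{double coset system}.
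\end{itemize}
\end{definition}

\subsection{Host--Kra--Ziegler factors and earlier classifications}

We write $\ZZ^k(X)$ for the $k$-th Host--Kra--Ziegler factor of an ergodic $\Gamma$-system $X$; see \cite[\S2]{jst}. The system has \emph{order $k$} (meaning order at most $k$) if $X=\ZZ^k(X)$. Factors of systems of order $k$ have order $k$, and $\ZZ^k(X)$ is the largest factor of $X$ of order $k$. The operation $\ZZ^k$ commutes with inverse limits \cite[Proposition A.2]{jst-towers}, and it is unaffected if we let a group act through a surjection onto $\Gamma$.

\begin{theorem}[Classifications by inverse limits]\label{known} Let $X$ be an ergodic $\Gamma$-system.
\begin{itemize}
\item[(i)] \cite{hk,griesmer} If $\Gamma$ is finitely generated, then $X$ has order $k$ if and only if it is an inverse limit of $k$-step nilsystems.
\item[(ii)] \cite{jst} For any $\Gamma$, the system $X$ has order $2$ if and only if it is an inverse limit of translational systems $G_n/\Lambda_n$ of degree $2$, with $G_n$ locally compact and $\Lambda_n$ a lattice.
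\end{itemize}
\end{theorem}

Rudolph \cite{rudolph} showed that the inverse limits are needed already for $\Gamma=\Z$ and $k=2$. The other results closest to ours are as follows.
\begin{itemize}
\item Shalom \cite{shalom2} represented systems of order $2$ as double coset systems. In \cite{shalom1} he treated direct sums of groups of prime order, and conjectured that, after extending the acting group, every system of order $k$ is a factor of a translational system of a $k$-step nilpotent Polish group.
\item For all $k$, a double coset representation is known when the structure groups are totally disconnected \cite{jst-td}. For $\Gamma$ of bounded exponent there is a translational extension with the same acting group \cite{jst-towers}. The question whether every $\bigoplus_\N\Z$-system of order $k$ is an inverse limit of translational systems of degree $k$ is posed in \cite[Question 1.5]{jst-td}.
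\item Candela and Szegedy \cite{cs} modelled systems of order $k$ by compact nilspaces. Candela, Gonz\'alez-S\'anchez and Szegedy represented compact nilspaces, without dynamics, as double coset spaces \cite{cgs-free}. They also showed that minimal $\bigoplus_\N\Z$-systems of order $k$ are factors of inverse limits of orbit closures of polynomial maps into nilmanifolds \cite{cgs-via}.
\item Ackelsberg, Jamneshan and Shalom \cite{ajs} proved that minimal systems of finite order are uniquely ergodic.
\end{itemize}

\subsection{Main results}

\begin{theorem}[Classification of $\Gamma$-systems of order $k$]\label{main}
Let $\Gamma$ be a countable abelian group, let $k\geq1$, and let $X$ be an ergodic $\Gamma$-system. Let $\tilde\Gamma\to\Gamma$ be any surjection from a countable torsion-free abelian group (for instance the identity, if $\Gamma$ is torsion-free), and view $X$ as a $\tilde\Gamma$-system. Then the following are equivalent:
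\begin{itemize}
\item[(i)] $X$ has order $k$.
\item[(ii)] $X$ is a factor of an ergodic translational $\tilde\Gamma$-system of degree $k$.
\item[(iii)] $X$ is isomorphic to a double coset system $K\backslash G/\Lambda$, where $G/\Lambda$ is an ergodic translational $\tilde\Gamma$-system of degree $k$ and $K$ is totally disconnected.
\end{itemize}
\end{theorem}

This proves Shalom's conjecture, and it removes the hypothesis of total disconnectedness from the double coset theorem of \cite{jst-td}. No inverse limit is involved.

Theorem \ref{main} differs from Theorem \ref{known}(ii) in three ways: we divide by $K$, we pass from $\Gamma$ to $\tilde\Gamma$, and $G$ need not be locally compact. Our second result shows that all three changes are necessary from order $3$ on, even if inverse limits and arbitrary nilpotency classes are allowed.

\begin{theorem}[Obstructions in order $3$]\label{counter}\
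\begin{itemize}
\item[(i)] Suppose that $\Gamma$ is not the product of a finitely generated group and a group of bounded exponent. Then some ergodic $\Gamma$-system of order $3$ is not an inverse limit of nilpotent translational systems.
\item[(ii)] Let $\Gamma=\Z[1/p]/\Z$ with $p$ prime. Then some ergodic $\Gamma$-system of order $3$ is not a factor of any ergodic inverse limit of nilpotent translational $\Gamma$-systems.
\item[(iii)] Let $\Gamma=\bigoplus_\N\Z$. Then some ergodic $\Gamma$-system of order $3$ is not a factor of any ergodic inverse limit of translational $\Gamma'$-systems $G_n/\Lambda_n$ of finite degree with $G_n$ locally compact, for any surjection $\Gamma'\to\Gamma$.
\end{itemize}
\end{theorem}

Part (i) answers \cite[Question 1.5]{jst-td}. Together with Theorem \ref{known}(i) it gives the following.

\begin{corollary}[Dichotomy for torsion-free groups]
Let $\Gamma$ be torsion-free and $k\geq3$. Every ergodic $\Gamma$-system of order $k$ is an inverse limit of nilpotent translational systems if and only if $\Gamma$ is finitely generated.
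\end{corollary}

\begin{remark}
We leave two questions open. We do not know whether $K$ can be taken compact in Theorem \ref{main}, as it can for $k=2$ \cite{shalom2}. We also do not decide whether a description by inverse limits holds for the infinitely generated groups excluded from Theorem \ref{counter}(i).
\end{remark}

\subsection{Overview of proof}

We model $X$ by a nilspace and look for an extension on which the translation group is transitive. The key step, in Section \ref{descent-sec}, is that every nilspace maps with totally disconnected fibers onto a nilspace with transitive translation group. This follows from a transfer argument, modelled on the fact that the order of a finite group annihilates its cohomology. The finite covers in \cite{cgs-via} go in the opposite direction, from a nilmanifold to the given nilspace.

In Section \ref{proof-sec} we extend $X$ until all finite nilspace extensions split. Translations then lift through every fibration with totally disconnected fibers, and this produces both $G$ and $K$. The idea of removing obstructions by iterated extension goes back to Austin \cite{austin}, and it is used to extract roots of polynomials in \cite{shalom2,jst-td}.

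Theorem \ref{counter} is proved in Section \ref{examples-sec}. The main example is inspired by Rudolph's, and by its double coset form in \cite{shalom2,jst}. The new feature in order $3$ is that the translates of a single map to a nilmanifold can generate a system that is not translational. By rigidity, inverse limits are then of no help.

\section{Notation}

\subsection{Nilspaces}

We follow \cite{acs,can1,can2,gmv1,gmv3}. A \emph{nilspace} is always compact, ergodic and of finite step, with cube sets $C^n(X)\subset X^{\{0,1\}^n}$, and morphisms are continuous. As the domain of a morphism, a discrete abelian group carries the cubes $(\gamma_0+\sum_r\omega_r\gamma_r)_\omega$.

For $c,c'\colon\{0,1\}^n\to X$, let $\langle c,c'\rangle_i$ be the map on $\{0,1\}^n\times\{0,1\}^i$ whose value at $(\omega,\omega')$ is $c'(\omega)$ if $\omega'=(1,\dots,1)$ and $c(\omega)$ otherwise. We write $x\sim_{i-1}x'$ if $\langle x,x'\rangle_i$ is a cube. The set $\Theta_i(X)$ of \emph{translations of height $i$} consists of the continuous maps $t\colon X\to X$ such that $\langle c,t\circ c\rangle_i$ is a cube for every cube $c$. A \emph{translation} is an element of $\Theta_1(X)$.

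A morphism $X\to B$ is a \emph{fibration} if, for each corner in $X$, every completion of its image lifts to a completion of the corner. A \emph{degree $j$ extension} of $X$ by a compact abelian group $A$ is a fibration and principal $A$-bundle $E\to X$ with the following property: the lifts of each cube form a torsor under the group generated by the maps $a1_F$, where $a\in A$ and $F$ is a face of codimension at most $j$. Extensions can be pulled back along morphisms and divided by closed subgroups of $A$.

A \emph{cocycle of degree $j\geq-1$} is a Borel map $\rho\colon C^{j+1}(X)\to A$ that is invariant under permutations of the coordinates, changes sign when one coordinate is reflected, and satisfies
\[
\rho(\langle c_0,c_2\rangle_1)=\rho(\langle c_0,c_1\rangle_1)+\rho(\langle c_1,c_2\rangle_1).
\]
For $j=-1$ it is just a Borel function. The \emph{coboundary} of a Borel function $f\colon X\to A$ is the cocycle $d_jf(c)=\sum_\omega(-1)^{|\omega|}f(c(\omega))$.

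\begin{proposition}[Basic facts about nilspaces]\label{facts}\
\begin{itemize}
\item[(i)] (Towers) A fibration $X\to B$ of $k$-step nilspaces factors as $X=E_k\to\dots\to E_0=B$, where $E_j\to E_{j-1}$ is a degree $j$ extension by a compact abelian group $A_j$. Its fibers are nilspaces, and any lift of a face of a cube extends to a lift of the cube. When $B$ is a point, $E_j=X/{\sim_j}$ and the $A_j$ are the \emph{structure groups} of $X$. A morphism that is surjective on structure groups is a fibration. A nilspace has a Haar measure, which has full support and is invariant under automorphisms.
\item[(ii)] (Inverse limits) A $k$-step nilspace is the inverse limit, along fibrations, of a sequence of $k$-step nilspaces of \emph{finite rank}, that is, with Lie structure groups.
\item[(iii)] (Cocycles) Degree $j$ extensions by $A$, up to isomorphism, correspond to cocycles of degree $j$ modulo coboundaries, compatibly with pullbacks and with quotients of $A$. Given a Borel section $s$, the value $\rho(c)$ is the element that must be subtracted from $s\circ c$ at the vertex $0$ to obtain a cube.
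\item[(iv)] (Translations) If $X$ is $k$-step, the $\Theta_i(X)$ are closed groups of automorphisms with $[\Theta_i,\Theta_j]\leq\Theta_{i+j}$ and $\Theta_{k+1}=\{1\}$. Translations act on $X/{\sim_j}$ and commute there with the $j$-th structure group.
\item[(v)] (Functoriality) If $\pi\colon X\to B$ is a fibration of nilspaces of finite rank, then for each $t$ in the identity component $\Theta_i^\circ(B)$ there is $\tilde t\in\Theta_i^\circ(X)$ with $\pi\tilde t=t\pi$.
\item[(vi)] (Lifting) Morphisms from $\Z^d$ lift through fibrations.
\end{itemize}
\end{proposition}

\begin{proof}
For (i)--(iv) see \cite{acs} and the accounts in \cite{can1,can2}; the relative tower in (i) is in \cite{gmv1}. Part (v) is the functoriality theorem of \cite{gmv3}, and (vi) is \cite[Corollary A.7]{cgs-p}.
\end{proof}

A \emph{profinite cover} is a fibration with totally disconnected fibers. A quotient of a totally disconnected compact space by a compact group is totally disconnected, so this is equivalent to all the groups $A_j$ in (i) being profinite.

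\begin{lemma}[Lifting from torsion-free groups]\label{lift}
If $\Gamma$ is torsion-free, then every morphism $\Gamma\to B$ lifts through every fibration $X\to B$.
\end{lemma}

\begin{proof}
For a finitely generated subgroup $\Gamma_1$, consider the set-theoretic lifts $\Gamma\to X$ whose restriction to $\Gamma_1$ is a morphism. They form a compact set, which is non-empty by Proposition \ref{facts}(vi). Intersect these sets.
\end{proof}

We also need a standard rigidity property, cf.\ \cite{acs}.

\begin{lemma}[Rigidity]\label{rigid}
For each nilspace $M$ of finite rank there is $\delta>0$ such that two morphisms from a nilspace $Y$ to $M$ coincide if they are uniformly $\delta$-close and agree at one point.
\end{lemma}

\begin{proof}
Any two points of $Y$ are the values at $0$ and $1$ of a morphism $\Z\to Y$: lift through the tower of $Y$, correcting by an affine map at each level. So it suffices to consider close morphisms $\Z\to M$ that agree at $0$. If they agree in $M/{\sim_{j-1}}$, their difference in $M/{\sim_j}$ is a polynomial map from $\Z$ to a small neighborhood of $0$ in a compact abelian Lie group. It lifts to a bounded real polynomial map, so it is constant, and hence zero.
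\end{proof}

\subsection{Topological models}

The \emph{dynamical $n$-cubes} of a compact $\Gamma$-space $(X,T)$ form the closure of the set of tuples $(T^{\omega_1\gamma_1+\dots+\omega_n\gamma_n}x)_\omega$. We call $X$ a \emph{topological system of order $k$} if it is minimal and any two dynamical $(k+1)$-cubes that agree at all but one vertex are equal.

\begin{theorem}[Topological models]\label{models}\
\begin{itemize}
\item[(i)] \cite{ggy} With its dynamical cubes, a topological system of order $k$ is a $k$-step nilspace on which $\Gamma$ acts by translations. A continuous factor map between such systems sends $\sim_j$ onto $\sim_j$ for each $j$, and so is a fibration.
\item[(ii)] \cite[Theorem 5.11]{cs} An ergodic $\Gamma$-system of order $k$ is isomorphic to a $k$-step nilspace, with its Haar measure, on which $\Gamma$ acts by translations.
\item[(iii)] \cite[Theorem D and \S2]{ajs} A topological system of order $k$ is uniquely ergodic, and it has order $k$ as a measure-preserving system.
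\end{itemize}
\end{theorem}

A topological system of order $k$ always carries its dynamical cubes and its unique invariant measure, which is the Haar measure.

\begin{lemma}[Basic facts about topological systems]\label{top}\
\begin{itemize}
\item[(i)] If $\Gamma$ acts by translations on a $k$-step nilspace and has a dense orbit, the action is a topological system of order $k$. In particular, every ergodic system of order $k$ has such a model.
\item[(ii)] If $E$ is a $k$-step nilspace, every minimal shift-invariant closed set of morphisms $\Gamma\to E$ is a topological system of order $k$, and its evaluation maps to $E$ are morphisms.
\item[(iii)] A measurable factor map between topological systems of order $k$ agrees almost everywhere with a continuous one.
\item[(iv)] A homeomorphism of a topological system of order $k$ that commutes with $\Gamma$ is a translation.
\item[(v)] An ergodic translational system of degree $k$ is a topological system of order $k$.
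\end{itemize}
\end{lemma}

\begin{proof}
(i) The action is distal by Proposition \ref{facts}(iv), hence minimal, and its dynamical cubes are cubes of the nilspace. An ergodic action with a measure of full support has a dense orbit, so the last claim follows from Theorem \ref{models}(ii).

(ii) The evaluation maps separate points and send dynamical cubes to cubes of $E$.

(iii) Let $J\subset Y\times X$ be the support of the graph joining $\nu$ of a factor map $Y\to X$. It is distal and has a dense orbit, so it is a topological system of order $k$. Thus $\nu$ is its Haar measure and $J\to Y$ is a fibration. If the tower of this fibration had a non-trivial group $A_j$, the highest one would act freely on the fibers and preserve $\nu$. This is impossible because $\nu$ is carried by a graph. So $J$ is the graph of a continuous map.

(iv) Let $h$ be the homeomorphism and let $c=(T^{\omega_1\gamma_1+\dots+\omega_n\gamma_n}x)_\omega$. If $T^{\eta_m}x\to hx$, then the cubes $\langle c,T^{\eta_m}\circ c\rangle_1$ converge to $\langle c,h\circ c\rangle_1$. Such cubes $c$ are dense.

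(v) The images of the Host--Kra cube groups of $(G_i)$ satisfy the axioms of a $k$-step nilspace on $G/\Lambda$, and $G$ acts by translations \cite[\S2.3]{can1}. By (i), we need only check that the cube sets are compact. The map $G_i\to G_i\Lambda/\Lambda$ is open by Effros' theorem. An open continuous surjection from a Polish space to a compact space is surjective on some compact subset, so $G_i=F_i(G_i\cap\Lambda)$ with $F_i$ compact. Reducing one upper face at a time, as in \cite[Appendix E]{gt}, writes each cube group as the product of a compact set and its subgroup of $\Lambda$-valued cubes.
\end{proof}

\section{Descent to a homogeneous nilspace}\label{descent-sec}

Call a nilspace $B$ \emph{homogeneous} if $\Theta_i(B)$ is transitive on each $\sim_{i-1}$-class, for every $i\geq1$. In this section we prove

\begin{theorem}[Homogeneous quotients]\label{homog}
Every $k$-step nilspace $X$ admits a profinite cover $X\to B$ onto a homogeneous $k$-step nilspace.
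\end{theorem}

The main ingredient is the following.

\begin{proposition}[Descent of cocycles]\label{descent}
Let $\pi\colon X\to B$ be a fibration with finite fibers, and let $\rho$ be a $\T$-valued cocycle of degree $j$ on $X$. Then
\[
m\rho=d_jf+\rho'\circ\pi
\]
for some integer $m\geq1$, some Borel $f\colon X\to\T$, and some cocycle $\rho'$ of degree $j$ on $B$.
\end{proposition}

\begin{proof}
By Proposition \ref{facts}(i), we may assume that $\pi$ is a degree $i$ extension by a finite group $A$, with $i\geq1$. We induct on $j$. For $j=-1$ take $f=\rho$.

Let $j\geq0$, and put $r=\min(i,j+1)$ and $l=j-r$, so that $-1\leq l<j$. For $a\in A$, define a cocycle of degree $l$ by
\[
\rho_a(c)=\rho(\langle c,c+a\rangle_r),\qquad c\in C^{l+1}(X).
\]
Let $F$ be the face $\{0,1\}^{l+1}\times\{(1,\dots,1)\}$ of $\{0,1\}^{j+1}$, which has codimension $r$. We claim that
\begin{equation}\label{face}
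\rho(c+a1_F)=\rho(c)+\rho_a(c|_F)\qquad\text{for all }c\in C^{j+1}(X).
\end{equation}
To see this, consider the map on $\{0,1\}^{l+1}\times\{0,1,2\}^r$ given by
\[
(\omega,u)\mapsto c(\omega,\min(u,1))+a1_{u=(2,\dots,2)},
\]
where the minimum is taken coordinatewise. Its restriction to any box, obtained by keeping two values of each coordinate of $u$, is a cube. By additivity, the value of $\rho$ on the outer box $\{0,2\}^r$ is the sum of its values on the $2^r$ unit boxes. The outer box is $c+a1_F$, the box $\{0,1\}^r$ is $c$, and the box $\{1,2\}^r$ is $\langle c|_F,c|_F+a\rangle_r$. Every other unit box is constant in some direction, so $\rho$ vanishes on it. This proves \eqref{face}.

Applying \eqref{face} to the cube $\langle c,c+a\rangle_r$ and an element $b\in A$ gives
\[
\rho_{a+b}(c)=\rho_a(c)+\rho_b(c+a).
\]
Summing over $b$, we see that the cocycle $\sigma=\sum_b\rho_b$ of degree $l$ satisfies
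\[
|A|\rho_a(c)=\sigma(c)-\sigma(c+a).
\]
By induction $m\sigma=d_lf+\sigma'\circ\pi$ for some $m,f,\sigma'$. The last term is unchanged when $c$ is replaced by $c+a$, so
\[
m|A|\rho_a(c)=d_lf(c)-d_lf(c+a)=-(-1)^r\,d_jf(\langle c,c+a\rangle_r).
\]
Hence the cocycle $\tilde\rho=m|A|\rho+(-1)^rd_jf$ has $\tilde\rho_a=0$ for all $a\in A$.

By \eqref{face} and symmetry, $\tilde\rho$ is invariant under adding $a1_{F'}$ for every face $F'$ of codimension $r$. Every face of codimension at most $i$ is a disjoint union of such faces. So $\tilde\rho$ is constant on the lifts of each cube of $B$, and $\tilde\rho=\rho'\circ\pi$ for some $\rho'$. The function $\rho'$ is Borel because $C^{j+1}(X)\to C^{j+1}(B)$ has a Borel section. It is a cocycle because pairs of adjacent cubes lift to pairs of adjacent cubes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homog}]
By Proposition \ref{facts}(i) and (ii), we can write $X=\varprojlim X_n$, where $X_0$ is a point and each $X_{n+1}\to X_n$ is an extension of degree between $1$ and $k$, either by a finite group or by $\T$. We construct compatible fibrations $X_n\to B_n$ with finite fibers, starting with $B_0=X_0$.

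If $X_{n+1}\to X_n$ is a finite extension, take $B_{n+1}=B_n$. Otherwise, Propositions \ref{descent} and \ref{facts}(iii) give $m\geq1$ and an extension $B_{n+1}\to B_n$ by $\T$, of the same degree, such that
\[
X_{n+1}/(\tfrac1m\Z/\Z)\cong X_n\times_{B_n}B_{n+1}.
\]
The resulting map $X_{n+1}\to B_{n+1}$ is a fibration with finite fibers.

Let $B=\varprojlim B_n$. The map $X\to B$ is a fibration by compactness. Its fibers are inverse limits of finite sets, so it is a profinite cover.

It remains to show that $B$ is homogeneous. Let $b=(b_n)$ and $b'=(b_n')$ satisfy $b\sim_{i-1}b'$. We find compatible $t_n\in\Theta_i^\circ(B_n)$ with $t_nb_n=b_n'$; their limit then lies in $\Theta_i(B)$ and maps $b$ to $b'$. Suppose that $t_n$ has been found and that $B_{n+1}\to B_n$ is a degree $j$ extension by $\T$. Lift $t_n$ to $t\in\Theta_i^\circ(B_{n+1})$ by Proposition \ref{facts}(v). Then $b'_{n+1}=tb_{n+1}+z$ for some $z\in\T$. If $j\geq i$, rotation by $z$ lies in $\Theta_i^\circ(B_{n+1})$, and we compose $t$ with it. If $j<i$, then $tb_{n+1}\sim_{i-1}b_{n+1}\sim_{i-1}tb_{n+1}+z$. So adding $z$ at one vertex of a constant $i$-cube gives a cube, which forces $z=0$.
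\end{proof}

\begin{remark}
If $X$ has finite rank, the construction terminates. Thus every nilspace of finite rank is a finite cover of a nilspace whose structure groups are tori.
\end{remark}

\section{Conclusion of the argument}\label{proof-sec}

In this section we prove Theorem \ref{main}. Fix $k$. Call a $k$-step nilspace \emph{split} if each of its extensions of degree $1\leq j\leq k$ by a finite group has a section that is a morphism.

\subsection{Translations of split nilspaces}

\begin{lemma}[Sections of profinite covers]\label{section}
Let $P\to Y$ be a profinite cover of $k$-step nilspaces, with $Y$ split. Then every point of $P$ lies on a section that is a morphism.
\end{lemma}

\begin{proof}
The cover is a tower of $k$ extensions by profinite groups, and each of these is the limit of a sequence of finite extensions. A morphism from $Y$ lifts through a finite extension, because the pullback to $Y$ has a section. By adding a constant we can prescribe the value of the lift at one point. Lift the identity map of $Y$ successively and pass to the limits.
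\end{proof}

\begin{proposition}[Lifting translations]\label{lift-trans}
Let $Y$ be split, let $\pi\colon Y\to B$ be a profinite cover, and let $t\in\Theta_i(B)$. Suppose that $y_0\sim_{i-1}y_1$ and $\pi(y_1)=t\pi(y_0)$. Then there is $\tilde t\in\Theta_i(Y)$ with $\pi\tilde t=t\pi$ and $\tilde ty_0=y_1$.
\end{proposition}

\begin{proof}
Consider the compact space
\[
P=\{(y,y')\in Y^2: y\sim_{i-1}y',\ \pi(y')=t\pi(y)\}.
\]
Declare $(c,c')\colon\{0,1\}^n\to P$ to be a cube if $\langle c,c'\rangle_i$ is a cube of $Y$. These cube sets are closed and satisfy the composition axiom, and both projections $P\to Y$ preserve cubes.

Let $(c,c')$ be an $n$-corner of $P$ with $n\geq1$, and let $\bar c$ be any completion of $c$ in $Y$. Then $\langle\bar c,c'\rangle_i$ is defined except at the top vertex, and it is a corner of $Y$. Indeed, its lower faces in the first $n$ directions are cubes by hypothesis, and those in the last $i$ directions are degenerate copies of $\bar c$. Its image in $B$ is completed by the cube $\langle\pi\bar c,t\pi\bar c\rangle_i$. Since $\pi$ is a fibration, this completion lifts. The lift is a cube $(\bar c,\bar c')$ of $P$ completing $(c,c')$.

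Thus $P$ has corner completion, which is unique in dimension $k+1$. It follows that being joined by a $1$-cube is a closed equivalence relation on $P$, and the class $P_0$ of $(y_0,y_1)$ is a $k$-step nilspace. The previous paragraph shows that the first projection $P_0\to Y$ is a fibration; surjectivity is the case $n=1$. Its fibers embed in fibers of $\pi$, so it is a profinite cover.

By Lemma \ref{section}, there is a morphism $y\mapsto(y,\tilde ty)$ from $Y$ to $P_0$ with $\tilde ty_0=y_1$. To say that it is a morphism is to say that $\tilde t\in\Theta_i(Y)$.
\end{proof}

\begin{corollary}[Split nilspaces are homogeneous]\label{split-homog}
A split nilspace $Y$ is homogeneous. Moreover, for every profinite cover $\pi\colon Y\to X$, the group $\{t\in\Theta_1(Y):\pi t=\pi\}$ is transitive on each fiber of $\pi$.
\end{corollary}

\begin{proof}
For the first claim, apply Proposition \ref{lift-trans} to the cover given by Theorem \ref{homog}. For the second, apply it with $i=1$ and $t$ the identity.
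\end{proof}

\subsection{Constructing a split extension}

\begin{lemma}[Finite extensions]\label{finite}
A nilspace $X$ has only countably many degree $j$ extensions by finite groups, up to isomorphism. If $X=\varprojlim X_n$ along fibrations, each such extension is pulled back from some $X_n$.
\end{lemma}

\begin{proof}
An extension $E\to X$ by a finite group $A$ is a locally trivial bundle, given by finitely many locally constant transition functions. By compactness and metrizability there are countably many such bundles, and each is the pullback of a bundle $E_n\to X_n$ for all large $n$.

Let $\Omega$ be the compact space of maps $\{0,1\}^{j+1}\to E$ lying over cubes of $X$. The cubes of $E$ are determined by the function $\sigma\colon\Omega\to A$ that records what must be subtracted at the vertex $0$ to obtain a cube. This function has closed graph, so it is locally constant. There are countably many such functions, which proves the first claim.

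For large $n$, the function $\sigma$ also factors through the corresponding space for $E_n$. If we use a Borel section pulled back from $E_n$, the cocycle of $E$ is therefore pulled back from a Borel function on $C^{j+1}(X_n)$. That function is a cocycle, since pairs of adjacent cubes lift. Now apply Proposition \ref{facts}(iii).
\end{proof}

\begin{proposition}[Split extensions]\label{split-ext}
Let $\Gamma$ be torsion-free and let $X$ be a topological $\Gamma$-system of order $k$. Then there is a continuous factor map $Y\to X$ with totally disconnected fibers, where $Y$ is a split topological $\Gamma$-system of order $k$.
\end{proposition}

\begin{proof}
Let $q\colon E\to X$ be the fiber product of all the finite extensions of $X$ of degree at most $k$, one from each isomorphism class. By Lemma \ref{finite}, this is a profinite cover of $k$-step nilspaces. Consider the set of morphisms $h\colon\Gamma\to E$ such that
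\[
q(h(\gamma))=T^\gamma q(h(0))\qquad\text{for all }\gamma\in\Gamma.
\]
It is compact and shift-invariant, and it is non-empty by Lemma \ref{lift}. Let $X'$ be a minimal subset. By Lemma \ref{top}(ii), $X'$ is a topological system of order $k$ and $h\mapsto h(0)$ is a morphism $X'\to E$.

The map $h\mapsto q(h(0))$ is a factor map $X'\to X$. Its fiber over $x$ lies in $\prod_\gamma q^{-1}(T^\gamma x)$, so it is totally disconnected. Since this map factors through $E$, every finite extension of $X$ of degree at most $k$ acquires a section when pulled back to $X'$.

Iterate this construction and let $Y$ be the inverse limit of $X\leftarrow X'\leftarrow X''\leftarrow\cdots$. It is a topological system of order $k$, its dynamical cubes are the limits of those of the stages, and $Y\to X$ has totally disconnected fibers. By Lemma \ref{finite}, a finite extension of $Y$ of degree at most $k$ comes from some stage. It has a section at the next stage, and hence over $Y$.
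\end{proof}

\subsection{Proof of Theorem \ref{main}}

Clearly (iii) implies (ii). By Lemma \ref{top}(v) and Theorem \ref{models}(iii), (ii) implies (i).

Assume (i), and model $X$ by a topological $\tilde\Gamma$-system of order $k$. Let $\pi\colon Y\to X$ be given by Proposition \ref{split-ext}. It is a profinite cover by Theorem \ref{models}(i). Put $G_i=\Theta_i(Y)$ and $G=G_1$, let $\Lambda$ be the stabilizer of a point, and let $\phi\colon\tilde\Gamma\to G$ be the action.

The group $G$ is closed in the homeomorphism group of $Y$, so it is Polish. It is transitive by Corollary \ref{split-homog}, so $Y\cong G/\Lambda$ by Effros' theorem. The same corollary shows that $G_i\Lambda/\Lambda$ is a $\sim_{i-1}$-class, which is compact. Haar measure is $G$-invariant, and it is $\tilde\Gamma$-ergodic by Theorem \ref{models}(iii). Thus $Y$ is an ergodic translational system of degree $k$.

Let $K=\{t\in G:\pi t=\pi\}$. This group is closed, and it is normalized by $\phi(\tilde\Gamma)$ because $\pi$ is equivariant. Its orbits are the fibers of $\pi$ by Corollary \ref{split-homog}. These fibers are totally disconnected, so the identity component of $K$ fixes every point and is trivial. Finally, $\pi$ is measure-preserving by unique ergodicity. Hence $X\cong K\backslash G/\Lambda$, which is (iii). \qed

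\section{Some examples of systems of order three}\label{examples-sec}

In this section we prove Theorem \ref{counter}. A \emph{generator} of a topological system $X$ of order $3$ is a morphism $\Phi\colon X\to M$ to a nilspace of finite rank such that the maps $\Phi\circ T^\gamma$ separate points. Such systems do not benefit from inverse limits.

\begin{lemma}[Removing the inverse limit]\label{nolimit}
Suppose that $X$ has a generator and is a factor of an ergodic inverse limit of systems $W_\alpha$. Then the factor map is measurable with respect to some $W_\alpha$.
\end{lemma}

\begin{proof}
By separability we may pass to an increasing sequence $W_n$. Let $Y_n$ be the topological model of $\ZZ^3(W_n)$. By Lemma \ref{top}(iii) we can form the topological inverse limit $Y=\varprojlim Y_n$, which models $\ZZ^3(\varprojlim W_n)$, and the factor map is given by a continuous $\pi\colon Y\to X$. The fibers of $Y\to Y_n$ are nilspaces, and their diameters tend to zero uniformly. By Lemma \ref{rigid}, for large $n$ the morphism $\Phi\pi$ is constant on these fibers. So are its translates, and hence so is $\pi$.
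\end{proof}

\subsection{First example: an adelic double coset system}\label{adelic}

We treat two cases together.
\begin{itemize}
\item[(A)] $P=\{p\}$ and $D=\Z[1/p]$. Fix $\theta\in\Z_p\setminus\Q$.
\item[(B)] $P$ is an infinite set of primes and $D=\sum_{p\in P}p^{-1}\Z$. Fix $\theta=(\theta_p)_{p\in P}$ with each of the values $0$ and $1$ occurring infinitely often, and no others.
\end{itemize}
Let $R=\Z[p^{-1}:p\in P]$ and $\OO=\prod_{p\in P}\Z_p$. Let $\A_f=\OO\otimes\Q$ be the restricted product of the $\Q_p$ for $p\in P$, and let $\A=\R\times\A_f$. Then $\A/R\cong(\R\times\OO)/\Z$ is compact. Its characters are $x\mapsto\psi(qx)$ for $q\in R$, where $\psi$ is a character whose kernel on $\A_f$ is $\OO$. The closed subgroup
\[
\OO_0=\{u\in\OO: Du\subset\OO\}
\]
is $\{0\}$ in case (A) and $\prod p\Z_p$ in case (B). In both cases it has Haar measure zero.

For any of the rings $\mathcal R$ above, or $\mathcal R=\Z$, let $N(\mathcal R)=\mathcal R^3\rtimes\mathcal R$, where $s\in\mathcal R$ acts by
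\[
(u_1,u_2,u_3)\mapsto\Big(u_1,\ u_2+su_1,\ u_3+su_2+\tbinom s2u_1\Big).
\]
We write elements as $n=(u_1,u_2,u_3;s)$ and use the filtration of degree $3$ with $N_2=\{s=u_1=0\}$ and $N_3=\{s=u_1=u_2=0\}$. Put
\[
L=N(\OO),\qquad \tilde X=N(\A)/N(R)=(N(\R)\times L)/N(\Z),\qquad M=N(\R)/N(\Z).
\]
The two descriptions of $\tilde X$ give the same nilspace, since they have the same structure groups. The group $N(\A_f)$ acts freely on $\tilde X$, and $N(\R)$ acts with dense orbits because $N(\Z)$ is dense in $L$. The quotient map $\tilde\Phi\colon\tilde X\to L\backslash\tilde X=M$ is a fibration, with groups $\OO^2,\OO,\OO$ in its tower.

Let $a=(\theta,0,0;1)\in L$. The group $N(\A_f)$ is uniquely divisible, so $t\mapsto a^t$ defines an action of $D$ on $\tilde X$, which commutes with $N(\R)$. Put $\ell(n)=u_1(n)-\theta s(n)$ and $[g,h]=ghg^{-1}h^{-1}$. For $n\in N(\A_f)$ we have
\begin{equation}\label{comm}
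u_2([a^t,n])=t\,\ell(n),\qquad\text{and}\qquad [a^t,n]=(0,0,t\,u_2(n);0)\ \text{ if }n\in N_2.
\end{equation}

\begin{lemma}[Ergodicity]\label{ergodic}
Every subgroup $D'$ of finite index in $D$ acts ergodically on $\tilde X$.
\end{lemma}

\begin{proof}
We follow Parry's argument \cite{parry}. Let $f\in L^2(\tilde X)$ be non-zero and $D'$-invariant. For $i=3$ and then $i=2$, we show that $f$ is $N_i(\A)$-invariant, given that it is $N_{i+1}(\A)$-invariant. By Fourier decomposition we may assume that $f$ transforms under $N_i(\A)$ by a character $\chi$ of $\A/R$. For $n\in N_{i-1}(\A_f)$, the function $f\circ n$ is an eigenfunction of $D'$ with eigenvalue $t\mapsto\pm\chi([a^t,n])$. For $n$ near the identity it is not orthogonal to $f$, so this eigenvalue is trivial. By \eqref{comm}, $\chi$ vanishes on $D'\cdot m\OO$ for some $m\geq1$. This set is not relatively compact in $\A_f$, so $\chi$ is trivial.

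It remains to consider characters $\psi(q_1s+q_2u_1)$ with $q_1,q_2\in R$. Such a character is invariant only if $(q_1+\theta q_2)D'\subset\OO$. In case (A) this gives $q_1+\theta q_2=0$. In case (B) it gives $q_1+\theta_pq_2\in p\Z_p$ for all large $p\in P$. In both cases $q_1=q_2=0$ by the choice of $\theta$.
\end{proof}

We now define
\[
K=\bigcap_{t\in D}a^{-t}La^t,\qquad X=K\backslash\tilde X,\qquad \Gamma_0=D/\Z.
\]
The compact group $K$ is normalized by $a^D$ and contains $a$, so $\Gamma_0$ acts on $X$. Let $\Phi\colon X\to M$ be induced by $\tilde\Phi$; its fibers are totally disconnected. Since $N(\A_f)$ acts freely, $x\mapsto(\Phi(T^\gamma x))_\gamma$ embeds $X$ in the space of morphisms $\Gamma_0\to M$. By Lemmas \ref{ergodic} and \ref{top}(ii), (v), $X$ is a topological system of order $3$ with generator $\Phi$. Every finite index subgroup of $\Gamma_0$ acts ergodically on it.

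Let $J=\{(u,s)\in\OO^2:u-\theta s\in\OO_0\}$. If $n\in K$, then $[a^t,n]\in L$ for all $t\in D$, so $\ell(n)\in\OO_0$ by \eqref{comm}. The coordinates $(u_1,s)$ therefore define a factor map onto a rotation,
\[
\zeta\colon X\to Z:=\A^2/(R^2+J).
\]
Since $J$ is null and $R^2$ is countable, the image of $\R^2$ in $Z$ is null. We will show that a nilpotent group can locally move $\zeta$ only along this image.

\subsection{Nilpotent groups containing the action}

\begin{lemma}[Commuting actions]\label{commuting}
Two commuting ergodic actions $T,S$ of countable abelian groups on one probability space have the same factor $\ZZ^3$, with the same topological model and the same cubes.
\end{lemma}

\begin{proof}
The action $S$ preserves $\ZZ^3(T)$. By Lemma \ref{top}(iii) and (iv), it acts on the model $Y$ by translations. So $(Y,S)$ is a topological system of order $3$ whose cubes are among those of $T$. In particular $\ZZ^3(T)\leq\ZZ^3(S)$. Now exchange $T$ and $S$.
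\end{proof}

\begin{lemma}[Action on the model]\label{action}
Let $W=G/\Lambda$ be an ergodic nilpotent translational $\Gamma_0$-system. In case (B), assume that every finite index subgroup of $\Gamma_0$ is ergodic. Then $G$ preserves $\ZZ^3(W)$ and acts continuously on its model $Y$ by nilspace automorphisms. The normal closure $A$ of $\phi(\Gamma_0)$ acts on $Y$ by translations, and in case (A) it is abelian.
\end{lemma}

\begin{proof}
The torsion elements of a nilpotent group form a subgroup, in which elements of coprime orders commute. Every divisible subgroup of this torsion group is central in it. (Use induction on the class, and the fact that a bilinear map on the product of a divisible group and a torsion group vanishes.) So in case (A), every conjugate of an element of $\phi(\Gamma_0)$ commutes with $\phi(\Gamma_0)$. In case (B), every conjugate of $\phi(1/p)$ commutes with the image of the subgroup of index $p$ in $\Gamma_0$. In both cases $A$ is generated by elements that commute with an ergodic subgroup of $\Gamma_0$. By Lemmas \ref{commuting} and \ref{top}(iii), (iv), $A$ preserves $\ZZ^3(W)$ and acts on $Y$ by translations.

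Let $g\in G$, and let $S=g^{-1}Tg$ be the conjugate of the given action $T$. It is ergodic and acts on $Y$ by translations. So $(Y,S)$ is a topological system of order $3$ whose cubes are among those of $T$, and $\ZZ^3(T)\leq\ZZ^3(S)=g^*\ZZ^3(T)$. The same holds for $g^{-1}$, so $g$ preserves $\ZZ^3(T)$. It induces an isomorphism $(Y,S)\to(Y,T)$, which is a homeomorphism by Lemma \ref{top}(iii). Hence $g^{-1}$ maps cubes of $Y$ to cubes, and by symmetry so does $g$.

The Polish group of automorphisms of $Y$ injects continuously into the unitary group of $L^2(Y)$, and $G$ maps continuously to this unitary group. So the homomorphism from $G$ to the automorphism group is Borel by the Lusin--Souslin theorem, and therefore continuous \cite{kechris}.
\end{proof}

\begin{proposition}[The obstruction]\label{obstruction}
In case (A), $X$ is not a factor of any ergodic nilpotent translational $\Gamma_0$-system. In case (B), $X$ is not isomorphic to one.
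\end{proposition}

\begin{proof}
Suppose that $W=G/\Lambda$ is such a system. Let $Y$ and $A$ be as in Lemma \ref{action}, and let $\pi\colon Y\to X$ be the continuous factor map. In case (B) we take $Y=X$ and $\pi$ the identity.

Fix a compact neighborhood $\mathcal V$ of the identity in $N(\R)$. For $g$ in a small open neighborhood $V$ of the identity in $G$, the morphisms $\Phi\pi g$ and $\Phi\pi$ are uniformly close. There is a small $\eps\in\mathcal V$ such that $\Phi\pi g$ and $\eps\Phi\pi$ agree at one point, and then Lemma \ref{rigid} gives
\begin{equation}\label{eps}
\Phi\pi g=\eps\,\Phi\pi.
\end{equation}
Fix $g\in V$ and $y\in Y$. Let $\tilde x,\tilde x'\in\tilde X$ lie over $\pi(y)$ and $\pi(gy)$. By \eqref{eps}, $\tilde x'=\eps n\tilde x$ for some $n\in L$. We claim that
\begin{equation}\label{claim}
\ell(n)\in\OO_0.
\end{equation}

\emph{Case (A).} The actions $T$ and $g^{-1}Tg$ commute and consist of translations, so
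\[
Q(t_1,t_2)=\Phi\pi(T^{t_1}g^{-1}T^{t_2}gy)
\]
is a $\Z^2$-periodic morphism $D^2\to M$. By Lemma \ref{lift} it lifts to a morphism $\tilde Q\colon D^2\to\tilde X$. After multiplying by an element of $L$ we have $\tilde Q(0,0)=\tilde x$.

A lift to $\tilde X$ of a morphism from $D$ or $D^2$ to $M$ is determined by its value at $0$. Indeed, at the first level of the tower of $\tilde\Phi$ where two lifts differ, their difference is a polynomial map into $\Z_p$ or $\Z_p^2$. Such a map is constant, because there is no non-zero homomorphism $\Z[1/p]\to\Z_p$.

We have $Q(t,0)=\tilde\Phi(a^t\tilde x)$ and, by \eqref{eps}, $Q(0,t)=\eps^{-1}\tilde\Phi(a^t\tilde x')=\tilde\Phi(a^tn\tilde x)$. Uniqueness of lifts gives
\[
\tilde Q(t,0)=a^t\tilde x,\qquad \tilde Q(0,t)=n^{-1}a^tn\,\tilde x.
\]
Since $Q$ is periodic and $a,n\in L$, uniqueness also gives
\[
\tilde Q(t_1+1,t_2)=a\,\tilde Q(t_1,t_2),\qquad \tilde Q(t_1,t_2+1)=n^{-1}an\,\tilde Q(t_1,t_2).
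\]
Computing $\tilde Q(1,1)$ in two ways, we see that $a$ commutes with $n^{-1}an$. So it commutes with $[a^{-1},n^{-1}]$, which is an element of $N_2$ with $u_2$-coordinate $\ell(n)$. By \eqref{comm}, $\ell(n)=0$.

\emph{Case (B).} The homeomorphism $h=\eps^{-1}g$ of $X$ satisfies $\Phi h=\Phi$. For $x\in X$, the map $r\mapsto r^{-1}h(rx)$ takes the connected group $N(\R)$ into a fiber of $\Phi$, so it is constant. Thus $h$ commutes with $N(\R)$. The two maps $\tilde z\mapsto h(K\tilde z)$ and $\tilde z\mapsto Kn\tilde z$ from $\tilde X$ to $X$ are $N(\R)$-equivariant and agree at $\tilde x$, so by density they agree everywhere. Since $a\in K$, evaluating at $a\tilde x$ gives $Kna\tilde x=Kn\tilde x$. Hence $nan^{-1}\in K$ and $[a,n]\in K$. Therefore $[a^t,[a,n]]\in L$ for all $t\in D$. By \eqref{comm}, $D\ell(n)\subset\OO$. This proves \eqref{claim}.

Let $\Sigma$ be the image of $\mathcal V$ in $Z$, which is compact and null. By \eqref{claim}, $\zeta\pi(gy)-\zeta\pi(y)\in\Sigma$ for all $g\in V$ and $y\in Y$. Let $\zeta_W\colon W\to Z$ be the factor map induced by $\zeta\pi$. Since $\zeta\pi$ sends $2$-cubes to parallelograms, each translation of $Y$ changes it by a constant. So each character of $\zeta_W$ is an eigenfunction of $A$, and by Lemma \ref{eigen} we may take $\zeta_W$ to be continuous. The measure on $W$ has full support, so
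\[
\zeta_W(gw)-\zeta_W(w)\in\Sigma\qquad\text{for all }g\in V\text{ and all }w\in W.
\]
The non-empty open set $Vw$ thus lies in the null set $\zeta_W^{-1}(\zeta_W(w)+\Sigma)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(i) and (ii)]
Part (ii) follows from Lemma \ref{nolimit} and case (A) of Proposition \ref{obstruction}.

For (i), we first show that $\Gamma$ has a quotient of the form $\Gamma_0$. If some $\Z[1/p]/\Z$ is a subquotient of $\Gamma$, then it is a quotient, since it is divisible. Suppose that this never happens. Then $\Gamma$ has finite torsion-free rank, so $\Gamma/\Gamma_1$ is a torsion group for some finitely generated $\Gamma_1$. Each $p$-component of $\Gamma/\Gamma_1$ has bounded exponent. Otherwise it would contain either $\Z[1/p]/\Z$ or a direct sum of cyclic groups of unbounded orders, and the latter maps onto $\Z[1/p]/\Z$. If only finitely many components were non-zero, we would have $m\Gamma\leq\Gamma_1$ for some $m\geq 1$. The torsion subgroup of $\Gamma$ would then have bounded exponent and a finitely generated free quotient, contrary to hypothesis. So $\Gamma$ maps onto $\bigoplus_{p\in P}\Z/p\Z$ for an infinite set $P$, which is case (B).

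View $X$ as a $\Gamma$-system. If it were an inverse limit of nilpotent translational systems, it would be isomorphic to one of them, say $G/\Lambda$, by Lemma \ref{nolimit}. After dividing $G$ by the kernel of its action, $\phi$ factors through $\Gamma_0$. This contradicts Proposition \ref{obstruction}.
\end{proof}

\begin{remark}
The system $X$ is the orbit closure of a polynomial map into the four-dimensional nilmanifold $M$. So polynomial orbit systems need not be nilpotent translational systems; compare \cite[Question 5.3]{cgs-via}.
\end{remark}

\subsection{Second example: failure of local compactness}

We now prove Theorem \ref{counter}(iii). Write the elements of $\Gamma=\Z\oplus\bigoplus_{i\geq1}\Z e_i$ as $(n,m)$, and choose reals $\alpha,\beta_1,\beta_2,\dots$ that together with $1$ are rationally independent. Let $N$ now be the Heisenberg group $\R^3$, with
\[
(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy'),
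\]
and with the filtration $N_2=\{x=0\}$, $N_3=\{x=y=0\}$ of degree $3$. Let $M=N/N(\Z)$, and let $\xi,\eta\colon M\to\T$ be the coordinates $x,y$. The map
\[
(n,m)\mapsto\Big(0,\ n\sum_i\beta_im_i,\ 0\Big)(\alpha n,0,0)N(\Z)
\]
is a morphism $\Gamma\to M$. Let $X$ be a minimal subset of its orbit closure under the shift. By Lemma \ref{top}(ii), $X$ is a topological system of order $3$, and evaluation at $0$ is a generator $\Phi_0$. For $i\geq1$ put $\Phi_i=\Phi_0T^{e_i}$. Then $\xi\Phi_i=\xi\Phi_0$, and
\[
\chi_0=\xi\Phi_0,\qquad \chi_i=\eta\Phi_i-\eta\Phi_0\quad(i\geq1)
\]
are continuous eigenfunctions with eigenvalues $\alpha n$ and $\beta_in$.

Suppose that the theorem fails for $X$. By Lemma \ref{nolimit}, $X$ is a factor of a single ergodic translational $\Gamma'$-system $W=G/\Lambda$ of finite degree with $G$ locally compact. The factor map is continuous by Lemma \ref{top}(iii) and (v). We regard $\Phi_i$ and $\chi_i$ as functions on $W$.

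We first note that a non-trivial integer combination $\chi$ of the $\chi_i$ is not null-homotopic on any non-empty compact open set $W''\subset W$. Indeed, $\chi$ is a factor map onto an irrational rotation, so it is a fibration. It is thus a tower of principal bundles with compact abelian groups. Each of these is an inverse limit of locally trivial bundles, so paths lift. Hence there is a path $(w_t)_{t\in\R}$ in $W''$ with $\chi(w_t)=\chi(w_0)+t$. So $\chi$ has no bounded continuous real lift on $W''$.

By the Gleason--Yamabe theorem, $G$ has an open subgroup $G'$ with arbitrarily small compact normal subgroups $U$ such that $G'/U$ is a Lie group. Fix one of them, $U_0$, and an integer $d\geq\max(1,\dim G'/U_0)$. Let $W'$ be a $G'$-orbit, which is compact and open. If $U\leq U_0$ is small enough, then on $W'$ the maps $\Phi_0,\dots,\Phi_d$ are uniformly close, and hence homotopic, to $U$-invariant maps $\Phi_0',\dots,\Phi_d'$. (Embed $M$ in Euclidean space, average over $U$, and retract.)

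Let $\mathcal M$ be a component of the compact manifold $U\backslash W'$. It is a homogeneous space of the connected nilpotent Lie group $H=(G'/U)^\circ$. The subgroup $H_0=(U_0/U)^\circ$ is compact and connected, so it is a central torus in $H$. Therefore $\mathcal M$ is a principal torus bundle over the compact nilmanifold $H_0\backslash\mathcal M$, whose dimension is at most $d$. Let $\Pi=\pi_1(\mathcal M)$, and let $\Pi_0$ be the image of the fundamental group of the fiber. Then $\Pi_0$ is central, and $\Pi/\Pi_0$ is the fundamental group of the base. So $\operatorname{Hom}(\Pi/\Pi_0,\Z)$ has rank at most $d$.

The map $\Phi_i'$ induces a homomorphism $\Pi\to N(\Z)$. Its first coordinate $h_0$ does not depend on $i$, because the maps $\xi\Phi_i'$ are close to each other. Call its second coordinate $v_i$, and put $h_i=v_i-v_0$ for $1\leq i\leq d$. The homomorphisms $h_0,\dots,h_d$ are linearly independent. Otherwise a non-trivial combination of $\chi_0,\dots,\chi_d$ would be null-homotopic on the preimage of $\mathcal M$ in $W'$.

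Let $c\in\Pi_0$. Its image in $N(\Z)$ commutes with the image of $\Pi$, so $h_0(c)v_i=v_i(c)h_0$ for $0\leq i\leq d$. Subtracting the case $i=0$ gives $h_0(c)h_i=h_i(c)h_0$, and so $h_0(c)=h_i(c)=0$. We have found $d+1$ independent homomorphisms $\Pi/\Pi_0\to\Z$, a contradiction. \qed

\appendix

\section{Continuity of eigenfunctions}

The following lemma was used in Proposition \ref{obstruction}. It needs neither local compactness nor a filtration compatible with $\Lambda$.

\begin{lemma}[Continuity of eigenfunctions]\label{eigen}
Let $W=G/\Lambda$ be an ergodic nilpotent translational $\Gamma$-system, and let $A$ be a normal subgroup of $G$ containing $\phi(\Gamma)$. Let $\chi\colon W\to\T$ be measurable, and suppose that for each $a\in A$ the function $\chi(aw)-\chi(w)$ is almost everywhere equal to a constant $\lambda(a)$. Then $\chi$ agrees almost everywhere with a continuous function.
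\end{lemma}

\begin{proof}
We begin with a general claim. Let $H/\Delta$ be a compact quotient of a nilpotent Polish group by a closed subgroup, and let $B$ be a normal subgroup of $H$. Then the closures of the $B$-orbits partition $H/\Delta$, and each carries at most one $B$-invariant probability measure.

The closures are the translates of $\overline{B\Delta}/\Delta$, so they form a partition. For uniqueness, induct on the number of groups in the sequence $B,[H,B],[H,[H,B]],\dots$ that act non-trivially. If there are none, the orbits are points. Otherwise the last such group commutes with the action of $H$. The homeomorphisms commuting with $H$ form the compact group $N_H(\Delta)/\Delta$, so the closure of that last group is a compact group $U$ of homeomorphisms. Every $B$-invariant measure is $U$-invariant, and so it is determined by its image in the quotient by $U$. The induction hypothesis applies to this quotient, and the claim follows.

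For $g\in G$, the function $\chi\circ g$ is an eigenfunction of $A$ with eigenvalue $a\mapsto\lambda(gag^{-1})$. Eigenfunctions with different eigenvalues have orthogonal exponentials, so the stabilizer $G'$ of $\lambda$ is an open subgroup of $G$. It contains $A$. Its orbits are open and $\Gamma$-invariant, so by ergodicity it is transitive on $W$.

Apply the claim to $H=G'\times\T$ acting on $W\times\T$, with $B=\{(a,\lambda(a)):a\in A\}$. The measure $\nu$ on the graph of $\chi$ is $B$-invariant and ergodic under the copy of $\Gamma$ in $B$. So it is supported on a single orbit closure $J$, which projects onto $W$. If $(w,z)$ and $(w,z+z')$ both lie in $J$, then rotation by $z'$ preserves $J$. By uniqueness it preserves $\nu$, which forces $z'=0$. Thus the compact set $J$ is the graph of a continuous function, and this function equals $\chi$ almost everywhere.
\end{proof}

\end{document}
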